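\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\hf}{\tfrac12}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Weyl bound with dropping conductor]{The Weyl bound for Rankin--Selberg $L$-functions with dropping conductor}
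\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Hecke--Maass cusp form for $\mathrm{SL}_2(\Z)$ with spectral parameter $\mu_f$, and fix a holomorphic or Maass Hecke cusp form $g$ for the same group. With $T=1+\mu_f+|t|$ and $P=1+|\mu_f-|t||$, we prove that
$$
L(1/2+it,f\otimes g)\ll_{g,\eps}T^{\eps}\big((TP)^{1/3}+T^{1/2}\big).
$$
This is the Weyl bound in terms of the analytic conductor $(TP)^2$ whenever $P\geq T^{1/2}$. We also prove the bound $T^{11/24+\eps}P^{5/12}$, which is subconvex for all $t$, including $t=\pm\mu_f$.
\end{abstract}

\maketitle

\section{Introduction}

An automorphic $L$-function of analytic conductor $\mathcal Q$ is $O(\mathcal Q^{1/4+\eps})$ on the critical line by convexity. A bound with a smaller exponent is called subconvex, and the bound $\mathcal Q^{1/6+\eps}$ is named after Weyl. For Rankin--Selberg $L$-functions on $\mathrm{GL}_2\times\mathrm{GL}_2$, the Weyl bound is known when one archimedean parameter grows. The problem is harder when two parameters grow together, and hardest when they are so close that the conductor drops.

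Let $f$ be a Hecke--Maass cusp form for $\mathrm{SL}_2(\Z)$ of eigenvalue $1/4+\mu_f^2$, $\mu_f>0$, and let $g$ be a fixed holomorphic or Maass Hecke cusp form for $\mathrm{SL}_2(\Z)$. In terms of their Hecke eigenvalues,
$$
L(s,f\otimes g)=\zeta(2s)\sum_{n\geq1}\frac{\lambda_f(n)\lambda_g(n)}{n^s}\qquad(\re s>1).
$$
At $s=1/2+it$ the conductor is $\mathcal Q\asymp(TP)^2$, where
$$
T=1+\mu_f+|t|,\qquad P=1+\big|\mu_f-|t|\big|.
$$
Jutila and Motohashi \cite{JM} showed that
\begin{equation}\label{JM}
L(\hf+it,f\otimes g)\ll\mu_f^{2/3+\eps}\qquad\text{for }|t|\ll\mu_f^{2/3}.
\end{equation}
They also obtained $\mu_f^{1/2}|t|^{1/4+\eps}$ for $\mu_f^{2/3}\ll|t|\ll\mu_f$ and $|t|^{3/4+\eps}$ for $\mu_f\ll|t|\ll\mu_f^{3/2-\eps}$. For fixed $f$, Blomer, Jana and Nelson \cite{BJN} proved the bound $(1+|t|)^{2/3+\eps}$. Sun \cite{Sun} used the $\delta$-method to obtain $T^{9/10+\eps}$ for all $t$ and $\mu_f$. None of these estimates is subconvex when $P\leq T^{1/2}$. In that range subconvexity is due to Michel and Venkatesh \cite{MV}, and Humphries and Yang \cite{HY} recently gave the explicit bound $(TP)^{1/2-1/64+\eps}$.

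We prove the following two theorems.

\begin{theorem}\label{thm1}
For all $f$ and all real $t$,
$$
L(\hf+it,f\otimes g)\ll_{g,\eps}T^{\eps}\big((TP)^{1/3}+T^{1/2}\big).
$$
In particular, $L(\hf+it,f\otimes g)\ll\mathcal Q^{1/6+\eps}$ whenever $P\geq T^{1/2}$.
\end{theorem}

\begin{theorem}\label{thm2}
For all $f$ and all real $t$,
$$
L(\hf+it,f\otimes g)\ll_{g,\eps}T^{11/24+\eps}P^{5/12}\leq(TP)^{1/2-1/24+\eps}.
$$
\end{theorem}

Theorem \ref{thm1} lowers Sun's exponent $9/10$ to $2/3$ for all $t$ and $\mu_f$, and it improves on $T^{2/3}$ as soon as the conductor drops. Theorem \ref{thm2} raises the saving $1/64$ of \cite{HY} to $1/24$ for these $L$-functions. For problems in which $g$ varies as well, see \cite{Gh,Wa,Xu}.

\begin{remark}
One would like the Weyl bound for every $P$, and we do not prove it for $P<T^{1/2}$. At $P=T^{1/2}$ our family has shrunk to a spectral window of length $T^\eps$. Beyond this point we can only amplify, and amplification gives the weaker Theorem \ref{thm2}.
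\end{remark}

Section \ref{outline} sketches the argument and names its sources, and Section \ref{prelim} collects the tools. Section \ref{main} derives both theorems from several moment and integral estimates, which are proved in Sections \ref{moments} and \ref{integrals}.

\bigskip
\noindent{\bf Notation.}
We fix a small $\eta>0$. The number $\eps>0$ is arbitrarily small in terms of $\eta$, and $A$ is arbitrarily large; both may change from line to line. Implied constants may depend on $g,\eta,\eps,A$. We write $a\lle b$ for $a\ll T^{O(\eta)}b$, with an absolute constant in the exponent, and $n\sim N$ for $N<n\leq2N$. \emph{Negligible} means $O(T^{-A})$. A function $U$ of one or more variables is \emph{flat} if $x^j\partial^jU\ll_jT^{\eps(|j|+1)}$ for every multi-index $j$. We fix a smooth $V$ on $(0,\infty)$ which vanishes on $[2,\infty)$ and satisfies $V(x)+V(1/x)=1$. Its Mellin transform $\widetilde V$ is odd, with a single pole, of residue $1$, at $0$. By $V_1$ we denote a fixed function in $C_c^\infty(0,\infty)$.

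\section{Outline of the proof}\label{outline}

This section is heuristic. We average over the forms $\pi$ whose eigenvalue is within $W\geq T$ of that of $f$. As in \cite{JM}, the Kuznetsov and Voronoi formulas lead to shifted convolution sums. We expand these spectrally by the method of Blomer and Harcos \cite{BH}. The outcome is a reciprocity relation of the kind used in \cite{MV,HY}:
\begin{equation}\label{sketch}
\sum_\pi|L(\hf+it,\pi\otimes g)|^2\ll W+W^{1/2}\sum_{r_\pi\asymp Y}a_\pi L(\hf,\pi)|L(\hf+2it,\pi)|,\qquad Y=\frac{TP}{W}.
\end{equation}
Here $a_\pi^2\approx Y^{-2}L(\frac12,g\otimes g\otimes\pi)$. We represent the $L$-values on the left by very long sums, so that the exact value $L(\frac12,\pi)\geq0$ appears on the right.

This positivity lets us use $L(\frac12,\pi)$ as a weight in the Cauchy--Schwarz inequality. We prove
\begin{equation}\label{sketch2}
\sum_{r_\pi\asymp Y}a_\pi^2L(\hf,\pi)\ll1,\qquad
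\sum_{r_\pi\asymp Y}L(\hf,\pi)|L(\hf+2it,\pi)|^2\ll Y^2+t.
\end{equation}
Then \eqref{sketch} is $\ll W+TP/W^{1/2}$, and $W=T+(TP)^{2/3}$ gives Theorem \ref{thm1}.

The second sum in \eqref{sketch2} is a shifted version of the cubic moment of Conrey and Iwaniec \cite{CI}. The first is a cuspidal analogue of the fifth moment of \cite{KY,BK,Kh}, and like Blomer and Khan \cite{BK} we approach it by reciprocity. Exceptional eigenvalues cause a loss in the archimedean fifth moment of \cite{Kh}. We avoid this loss by a recursion in the spirit of Deshouillers and Iwaniec \cite{DI}.

For Theorem \ref{thm2} we take $W=TP$ and insert the amplifier of Duke, Friedlander and Iwaniec (see \cite{DFI}), supported on primes $p\sim K$ or their squares. In the worst case the dual forms have level $\ell=p_1^2p_2^2$. We then combine a fifth moment in the level aspect, the Weyl bound for square level \cite{HPY}, and a level $\ell$ version of Jutila's spectral mean square \cite{Ju}.

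\section{Preliminaries}\label{prelim}

\subsection{Automorphic forms for $\mathrm{PGL}_2$}

Let $G=\mathrm{PGL}_2(\R)$, $a(y)=\mat y001$, $n(x)=\mat1x01$ and $w_0=\mat0{-1}10$. Let $\Gamma_\ell\subset G$ be the image of the matrices in $\mathrm{GL}_2(\Z)$ with lower left entry divisible by $\ell$. We give $\Gamma_\ell\backslash G$ the probability measure. The symbol $\cS$ denotes an $L^2$-Sobolev norm on a unitary representation, whose order may change from line to line.

Let $\cA(\ell)$ be the set of cuspidal or unitary Eisenstein representations $\pi$ with trivial central character and conductor $q_\pi\mid\ell$. The Eisenstein ones are $\chi|\cdot|^{i\tau}\boxplus\bar\chi|\cdot|^{-i\tau}$. The Casimir operator $\Omega$ acts on $\pi$ by $\Lambda_\pi=1/4+r_\pi^2$, where $r_\pi=i(k-1)/2$ for a holomorphic form of weight $k$. We identify $\pi_\infty$ with its Kirillov model $L^2(\R^\times,\mathrm d^\times y)$. A smooth vector $w$ gives an automorphic form $\varphi_{\pi,w}$, new at all finite places, whose nonconstant part at $n(x)a(y)$ is
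$$
\sum_{n\neq0}\frac{\lambda_\pi(|n|)}{\sqrt{|n|}}w(ny)e(nx).
$$

Call $\ell\leq T^{1/2}$ \emph{admissible} if it is $1$ or a product of at most four primes $p>T^{1/12}$ with $|\lambda_g(p)|\leq\log T$. For such $\ell$, a smooth and rapidly decreasing function $F$ on $\Gamma_\ell\backslash G$ has the spectral expansion (see \cite{BH,MV})
\begin{equation}\label{spectral}
F=\langle F,1\rangle+\int_{\cA(\ell)}\sum_{d\mid\ell/q_\pi}\varphi_{\pi,w_{\pi,d}}(a(d)\,\cdot)\dd\pi,
\end{equation}
where $w_{\pi,d}$ depends $G$-equivariantly on $F$. The measure $\mathrm d\pi$ gives a cuspidal $\pi$ the mass $\|w\|^2/\|\varphi_{\pi,w}\|^2=(q_\pi(2+|\Lambda_\pi|))^{o(1)}$ (see \cite{HL}). On the Eisenstein spectrum it is $\asymp|L(1+2i\tau,\chi^2)|^{-2}\mathrm d\tau$. The normalized inner products of distinct translates of a newvector are $O(p^{-1/4})$ for some $p\mid\ell$. Hence the density of $\|F\|^2$ at $\pi$ is $\asymp\sum_d\|w_{\pi,d}\|^2$. If $q_\pi=\ell$ we drop the index $d$, and the density is exactly $\|w_\pi\|^2$.

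We use the following known facts.
\begin{enumerate}
\item[(F1)] $L(\frac12,\pi)\geq0$ \cite{Guo}.
\item[(F2)] $\sum_{n\leq x}|\lambda_\pi(n)|^2\ll x(xq_\pi(2+|\Lambda_\pi|))^\eps$ \cite[Proposition 19.6]{DFI}, and $\sum_{n\leq x}\lambda_g(n)^2\ll x$.
\item[(F3)] $w(y)\ll|y|^{1/3}\cS(w)$ uniformly in $\pi$. This follows from \cite[\S3.2]{MV} and the exponent $7/64$ of \cite{KS}.
\item[(F4)] If $q_\pi$ is the square of an odd squarefree number, then $L(\frac12,\pi)\ll(q_\pi(1+|\Lambda_\pi|))^{1/6+\eps}$. This is \cite[Corollary 1.2]{HPY} for cuspidal $\pi$, and it follows from \cite{PY} for Eisenstein $\pi$.
\end{enumerate}

For $(n,\ell)=1$ define the operator $A_n$ on $L^2(\Gamma_\ell\backslash G)$ by
$\langle A_nF,F'\rangle=\int_{\Gamma_{\ell n}\backslash G}F(a(n)x)\overline{F'(x)}\dd x$.
The Hecke operator with eigenvalues $\lambda_\pi(n)/\sqrt n$ is
\begin{equation}\label{hecke}
\TT_n=\sum_{e^2\mid n}\frac{[\Gamma_1:\Gamma_{n/e^2}]}{n}A_{n/e^2}.
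\end{equation}
The coefficients here are positive and $O(n^\eps e^{-2})$.

\subsection{Shifted convolution sums}

Let $\pi_g$ be the Kirillov model of $g$, and write $\varphi_v$ for the form attached to $v\in\pi_g$. Then $\overline{\varphi_v}=\varphi_{v^*}$ with $v^*(y)=\overline{v(-y)}$. The standard basis of $\mathfrak{sl}_2$ acts by
$$
\mathbf e=2\pi iy,\qquad\mathbf h=2y\partial_y,\qquad\mathbf f=\frac{i}{2\pi}\Big(y\partial_y^2+\frac{\Lambda_g}{y}\Big).
$$
We view vectors of $\pi_g\otimes\pi_g$ as functions $v(y_1,y_2)$. For the diagonal action of $G$,
\begin{equation}\label{casimir}
\Omega=2\Lambda_g-\hf\mathbf h_1\mathbf h_2-\mathbf e_1\mathbf f_2-\mathbf f_1\mathbf e_2
=y_1y_2(\partial_1-\partial_2)^2+\Lambda_g\frac{(y_1+y_2)^2}{y_1y_2}.
\end{equation}
For any $\ell\geq1$ put $F_{\ell,v_1\otimes v_2}(x)=\varphi_{v_1}(a(\ell)x)\varphi_{v_2}(x)$, and extend this linearly to smooth $v$. As $g$ is cuspidal,
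\begin{equation}\label{sup}
\|F_{\ell,(x_1\otimes x_2)v}\|_\infty\ll\cS(v)\qquad\text{uniformly in $\ell$ and $x_1,x_2\in G$}.
\end{equation}

For admissible $\ell$, let $w_{\pi,d}(v)$ be the components of $F_{\ell,v}$ in \eqref{spectral}. Suppose that $v\in C_c^\infty((\R^\times)^2)$. Since $\mathbf e$ acts by $2\pi i(y_1+y_2)$, the value $w_{\pi,d}(v)(1)$ depends only on the restriction of $v$ to the line $y_1+y_2=1$. Using also the action of $a(y)$, we obtain distributions $\kappa_{\pi,d}$ on $\R\setminus\{0,1\}$ with
\begin{equation}\label{kappa}
w_{\pi,d}(v)(y)=\kappa_{\pi,d}\big(\xi\mapsto v(y\xi,y(1-\xi))\big).
\end{equation}
The $h$-th Fourier coefficient of \eqref{spectral} at $a(1/h)$ gives, for $h\geq1$ and $u\in C_c^\infty(\R\setminus\{0,1\})$,
\begin{equation}\label{shifted}
\sum_{\substack{\ell n+m=h\\mn\neq0}}\frac{\lambda_g(|m|)\lambda_g(|n|)}{\sqrt{|mn|}}\,u\Big(\frac{\ell n}h\Big)
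=\int_{\cA(\ell)}\sum_{d\mid(h,\ell/q_\pi)}\frac{\lambda_\pi(h/d)}{\sqrt{h/d}}\kappa_{\pi,d}(u)\dd\pi.
\end{equation}

\subsection{Summation formulas}

We use the Kuznetsov and Petersson formulas together, with one test function. The next lemma is proved in Section \ref{integrals}.

\begin{lemma}\label{kuz}
Let $\nu\geq0$ and $T^{\eta/2}(1+\nu)\leq W\leq T^2$. Put $H(\pi)=\exp(-(r_\pi^2-\nu^2)^2/W^2)$. There are a number $H_0\ll W$ and a function $\phi$ such that
$$
\Delta_\ell(m,n)=H_0\delta_{m=n}+\sum_{\ell\mid c}\frac{S(m,n;c)}c\phi\Big(\frac{4\pi\sqrt{mn}}c\Big)
$$
satisfies $\Delta_1(m,n)=\int_{\cA(1)}H(\pi)\lambda_\pi(m)\lambda_\pi(n)\dd\pi$ and, for admissible $\ell$,
$$
\int_{\cA(\ell)}H(\pi)\Big|\sum_nb_n\lambda_\pi(n)\Big|^2\dd\pi\ll\ell\sum_{m,n}b_m\overline{b_n}\Delta_\ell(m,n).
$$
Moreover, with $\omega_\nu(x)=x-\int_x^\infty(\sqrt{1+4\nu^2/y^2}-1)\dd y$,
\begin{equation}\label{phi}
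\phi(x)=\frac W{\sqrt x}\sum_\pm e^{\pm i\omega_\nu(x)}\phi_\pm(x)+O(T^{-A}\min(x,1)),
\end{equation}
where the $\phi_\pm$ are flat and supported on $x\geq WT^{-\eps}$.
\end{lemma}

For $(a,c)=1$ and $b\in C_c^\infty(0,\infty)$, the Voronoi formula \cite[Theorem A.4]{KMV} reads
$$
\sum_m\lambda_g(m)e\Big(\frac{am}c\Big)b(m)=\frac1c\sum_\pm\sum_m\lambda_g(m)e\Big(\mp\frac{\bar am}c\Big)\int_0^\infty b(y)J_g^\pm\Big(\frac{4\pi\sqrt{my}}c\Big)\dd y.
$$
Here $J_g^+(z)=\sum_\pm e^{\pm iz}j_\pm(z)$ with $z^k\partial^kj_\pm\ll(1+z)^{-1/2}$, and $z^k\partial^kJ_g^-\ll(1+z)^{-A}$.

\subsection{Exponential integrals}

Let $U$ be flat and supported on a dyadic box with $x_1\asymp X_1$. Suppose that $x^j\partial^j\varrho\ll Z$ for all $j\neq0$, where $Z\geq T^{\eta/2}$. If $|x_1\partial_1\varrho|\gg Z$, then $\int Ue^{i\varrho}\dd x_1\ll X_1Z^{-A}$. If $|x_1^2\partial_1^2\varrho|\gg Z$ and $x_1^0$ is the stationary point, then
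$$
\int Ue^{i\varrho}\dd x_1=X_1Z^{-1/2}e^{i\varrho(x_1^0)}U^\natural+O(X_1Z^{-A}),
$$
with $U^\natural$ flat in the remaining variables. See \cite[\S8]{BKY} and \cite{KPY}. We also use van der Corput's second derivative test for sums and for integrals. The variables of a flat function on a dyadic box can be separated by Mellin inversion at the cost of $T^\eps$.

\section{Proof of the main theorems}\label{main}

\subsection{Reduction}

We may assume that $t>0$ and that $T$ is large. By \eqref{JM} we may also assume that $t\gg T^{2/3}$. Let
$$
T^\eta\big(T+(TP)^{2/3}\big)\ll W\leq T^2.
$$
Considering the cases $t\geq\mu_f/2$ and $t<\mu_f/2$ separately, we find that
\begin{equation}\label{Wcond}
t/W\ll T^{-\eta},\qquad\mu_f^2/W\ll tT^{-\eta}.
\end{equation}
Let $H$ be as in Lemma \ref{kuz} with $\nu=\mu_f$. Let $X_0=T^B$ for a large absolute constant $B$. For admissible $\ell$ and $X_0T^{-1}\leq X\leq X_0$ put
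$$
L_\pi(\ell;X)=\sum_{k,n\geq1}\frac{\lambda_\pi(\ell n)\lambda_g(n)}{(k^2n)^{1/2+it}}V\Big(\frac{k^2n}X\Big),\qquad
\cM(\ell)=\int_{\cA(1)}H(\pi)L_\pi(1;X_0^2)\overline{L_\pi(\ell;X)}\dd\pi.
$$
Our bounds for $\cM(\ell)$ will be uniform in $X$. The range $|\Lambda_\pi|>T^3$ contributes negligibly. In the remaining range, a contour shift shows that $L_\pi(1;X)$ and $L_\pi(1;X_0^2)$ equal $L(\frac12+it,\pi\otimes g)$ up to a negligible error. The pole that occurs for $\pi=g$ is negligible because $t$ is large. Hence
\begin{equation}\label{positivity}
|L(\hf+it,f\otimes g)|^2\lle|\cM(1)|+1.
\end{equation}

\subsection{Applying the Kuznetsov and Voronoi formulas}

Apply Lemma \ref{kuz} to $\cM(\ell)$. The diagonal is $\lle W/\sqrt\ell$ by (F2). In the other terms we replace $\phi$ by the main term of \eqref{phi}, and cut this smoothly into pieces $Wx^{-1/2}e^{i\epsilon\omega_\nu(x)}b(x)$. Here $\epsilon=\pm1$, and $b$ is flat and supported on $x\asymp x_1\gg WT^{-\eps}$. Only $O(\log T)$ pieces occur.

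Let $k_1,m$ be the variables of $L_\pi(1;X_0^2)$. We open the Kloosterman sum, apply the Voronoi formula in $m$, and use
$\sum_{k_1c=q}S(h,0;c)=q\mathbf 1_{q\mid h}$.
Up to a bounded factor, each piece becomes
\begin{equation}\label{afterV}
\frac W{\sqrt\ell}\sum_\pm\sum_{k,m,n}\frac{\lambda_g(m)\lambda_g(n)}{(kn)^{1-2it}}V\Big(\frac{k^2n}X\Big)\sum_{q\mid\ell n\mp m}q^{-2it}I^\pm\Big(\frac m{\ell n};b_q\Big),
\end{equation}
where $b_q(x)=b(x)V\big((qx/4\pi X_0)^2/\ell n\big)$ and
$$
I^\pm(y;b)=\int_0^\infty x^{-1/2-2it}e^{i\epsilon\omega_\nu(x)}b(x)J_g^\pm(x\sqrt y)\dd x.
$$

\begin{lemma}\label{lemI}
Put $\xi=1/(1-y)$, $\Xi=x_1/t$ and $\beta=1-\mu_f^2/t^2$. Up to $O((T+y)^{-A})$, we have $I^-(y;b)=0$ and
$$
I^+(y;b)=t^{-1/2}|\xi|^{-2it}e^{i\psi(\xi)}U(\xi),\qquad
\psi'(\xi)=-\frac t\xi\bigg(\sqrt{1+\frac\beta{\xi-1}}-1\bigg),
$$
where $U$ is flat and supported on $\epsilon\xi\asymp\Xi$.
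\end{lemma}

Thus only the terms with $h=\ell n-m\neq0$ and $|\xi|=\ell n/|h|\asymp\Xi$ matter. For these $qx\ll\ell nt$, so that $b_q=b$. Also $q^{-2it}n^{2it}|\xi|^{-2it}=\ell^{-2it}(|h|/q)^{2it}$, so the sum over $q$ produces $\sigma_{2it}(|h|)=\sum_{d\mid h}d^{2it}$. We absorb a factor $\sqrt y$ into $U$ and adjust the signs of $m,n,h$. This gives
\begin{equation}\label{MO}
\cM(\ell)\lle\frac W{\sqrt\ell}+\frac W{\sqrt t}\sum_u|\cO_\ell(u)|,
\end{equation}
where
$$
\cO_\ell(u)=\sum_{k,h\geq1}\frac{\sigma_{2it}(h)}{k^{1-2it}}\sum_{\ell n+m=h}\frac{\lambda_g(|m|)\lambda_g(|n|)}{\sqrt{|mn|}}\,u\Big(\frac{\ell n}h\Big)V\Big(\frac{k^2|n|}X\Big).
$$
The sum in \eqref{MO} is over $O(\log T)$ functions $u=e^{i\psi}U$ as in Lemma \ref{lemI}, and these do not depend on $\ell$. Put $Y=t|\beta|/\Xi$. By \eqref{Wcond} we have $(1+|\beta|)/\Xi\ll T^{-\eta/2}$. Hence $\xi^j\psi^{(j)}\ll Y$ for $j\geq1$, and
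\begin{equation}\label{XiY}
\Xi\gg WT^{-\eps}/t,\qquad Y\ll T^{1+\eps}P/W\ll(TP)^{1/3}T^{-\eta/2}\ll tT^{-\eta/2}.
\end{equation}

\subsection{Spectral decomposition}

Let $v_u(y_1,y_2)=u(\Xi y_1)b_0(y_2)$, where $b_0\in C_c^\infty(\R^\times)$ is fixed and equals $1$ on a large compact set. By \eqref{kappa} and (F3),
\begin{equation}\label{soft}
\kappa_{\pi,d}(u)=w_{\pi,d}(v_u)(1/\Xi)\ll\Xi^{-1/3}\sum_D\|w_{\pi,d}(Dv_u)\|,
\end{equation}
where $D$ runs over a fixed finite set of differential operators. The Sobolev norm of $v_u$ of order $j\geq1$ is $\ll(T^\eps(1+Y))^{O(j)}$. So if $Y\leq T^\eta$, then \eqref{sup} and repeated application of $\Omega$ allow us to assume $|\Lambda_\pi|\lle1$. The case $Y>T^\eta$ will occur only with $\ell=1$, and there we need more.

\begin{lemma}\label{lemK}
There are fixed $c_2>c_1>0$ and $v_1,v_2\in C_c^\infty(\R^\times)$ such that the following holds for $\ell=1$, $Y>T^\eta$ and any flat $U$ supported on $\epsilon\xi\asymp\Xi$.

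{\rm(1)} If $\Lambda_\pi\notin[c_1Y^2,c_2Y^2]$, then $\kappa_\pi(u)\ll(T+|\Lambda_\pi|)^{-A}$.

{\rm(2)} Otherwise $\kappa_\pi(u)\lle\Xi^{-1/2}\|w_\pi(v_1\otimes a(Y^2)v_2)\|$.
\end{lemma}

By Mellin inversion and \eqref{shifted},
\begin{equation}\label{mellin}
\cO_\ell(u)=\int_{\cA(\ell)}\frac1{2\pi i}\int_{(1)}\widetilde V(s)\Big(\frac{\ell X}\Xi\Big)^s\sum_d\kappa_{\pi,d}\big(u|\xi/\Xi|^{-s}\big)Z_{\pi,d}(s)\dd s\dd\pi,
\end{equation}
where
$$
Z_{\pi,d}(s)=\zeta(1+2s-2it)\sum_h\frac{\lambda_\pi(h)\sigma_{2it}(dh)}{h^{1/2}(dh)^s}=L(\hf+s,\pi)L(\hf+s-2it,\pi)E_{\pi,d}(s).
$$
The factor $E_{\pi,d}$ is a product over $p\mid\ell$. It is holomorphic and $\ll\ell^{O(1)}$ for $\re s\geq-1/4$, and $E_{\pi,d}(0)\ll1$.

If $\Xi\geq X^{9/10}$, then \eqref{soft} gives $\cO_\ell(u)\ll T^{O(1)}X\Xi^{-4/3}\ll1$, since $B$ is large. Otherwise we move the contour to $\re s=-1/4$, where the integral is $\ll T^{O(1)}X^{-1/40}\ll1$.

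Apart from $s=0$, poles occur only for $\pi=|\cdot|^{i\tau}\boxplus|\cdot|^{-i\tau}$, at $s=\frac12\pm i\tau$ and $s=\frac12+2it\pm i\tau$. By the decay of $\widetilde V$, only $|s|\leq T^\eps$ matters. Hence the range $|\tau|>t/2$ may be discarded before the shift, by \eqref{XiY} and the truncations above, and the poles at $\frac12+2it\pm i\tau$ are then negligible. Let $\mathcal P_\ell(u)$ be the contribution of the poles at $\frac12\pm i\tau$. It is negligible for $Y>T^\eta$ by Lemma \ref{lemK}(1).

\begin{lemma}\label{lemP}
If $Y\leq T^\eta$, then $\mathcal P_\ell(u)\lle\sqrt{t/\ell}$.
\end{lemma}

Lemmas \ref{lemI}--\ref{lemP} are proved in Section \ref{integrals}. Adding the residue at $s=0$, we arrive at
\begin{equation}\label{dual}
\cO_\ell(u)\lle\sqrt{t/\ell}+\int_{\cA(\ell)}\sum_d|\kappa_{\pi,d}(u)|\,L(\hf,\pi)\,|L(\hf+2it,\pi)|\dd\pi.
\end{equation}

\subsection{The unamplified moment}

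The following two estimates are proved in Section \ref{moments}. In both, $\pi$ runs over the elements of $\cA(1)$ with $c_1Y^2\leq\Lambda_\pi\leq c_2Y^2$.

\begin{proposition}\label{fifth}
For fixed $v_1,v_2\in C_c^\infty(\R^\times)$ and large $Y$,
$$
\int\|w_\pi(v_1\otimes a(Y^2)v_2)\|^2L(\hf,\pi)\dd\pi\ll Y^\eps.
$$
\end{proposition}

\begin{proposition}\label{cubic}
For $T^\eta<Y\ll tT^{-\eta/2}$,
$$
\int L(\hf,\pi)|L(\hf+2it,\pi)|^2\dd\pi\lle Y^2+t.
$$
\end{proposition}

Let $\ell=1$. If $Y\leq T^\eta$, then \eqref{soft}, \eqref{dual} and the convexity bound give $\cO_1(u)\lle\sqrt t$. If $Y>T^\eta$, we insert Lemma \ref{lemK} into \eqref{dual} and apply the Cauchy--Schwarz inequality with the weight $L(\frac12,\pi)\geq0$. By the two propositions and \eqref{XiY},
$$
\cO_1(u)\lle\sqrt t+\Big(\frac{Y^2+t}\Xi\Big)^{1/2}\lle\sqrt t,
$$
because $Y^2+t\ll W$. So \eqref{MO} gives
\begin{equation}\label{M1}
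\cM(1)\lle W.
\end{equation}
Take $W=T^\eta(T+(TP)^{2/3})$ in \eqref{positivity}. As $\eta$ is arbitrary, this proves Theorem \ref{thm1}.

\subsection{The amplified moment}

For $P\geq T^{1/10}$, Theorem \ref{thm2} follows from Theorem \ref{thm1}. So let $P<T^{1/10}$, and hence $t\asymp T$. Put
$$
W=T^{1+\eta}P,\qquad K=T^{1/12}P^{1/6}.
$$
Then $\Xi\gg P$ and $Y\ll1$ by \eqref{XiY}, and only $|\Lambda_\pi|\leq T^\eta$ matters in \eqref{dual}. Let $\mathbb P$ be the set of primes $p\sim K$ with $|\lambda_g(p)|\leq\log T$. By (F2), $|\mathbb P|\gg K/\log K$. The next two estimates are also proved in Section \ref{moments}.

\begin{proposition}\label{second}
For admissible $\ell>1$,
$$
\int_{\pi\in\cA(\ell),\ |\Lambda_\pi|\leq T^\eta}|L(\hf+2it,\pi)|^2\dd\pi\lle\ell^{1/3}T^{2/3}.
$$
\end{proposition}

\begin{proposition}\label{level}
Let $v$ be one of the vectors $Dv_u$, and let $\ell=p_1^2p_2^2$ with distinct $p_1,p_2\in\mathbb P$. Then
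$$
\int_{q_\pi<\ell}\sum_d\|w_{\pi,d}(v)\|^2\dd\pi\lle\frac1K,\qquad
\sum_{p_1\neq p_2}\int_{q_\pi=\ell}\|w_\pi(v)\|^2L(\hf,\pi)\dd\pi\lle K^2.
$$
\end{proposition}

We insert \eqref{soft} into \eqref{dual} and apply the Cauchy--Schwarz inequality and Proposition \ref{second}. Note that $t^{-1/2}P^{-1/3}T^{1/3}\asymp K^{-2}$. With the convexity bound $L(\frac12,\pi)\lle q_\pi^{1/4}$, \eqref{MO} gives
\begin{equation}\label{Ml}
\cM(\ell)\lle W\big(\ell^{-1/2}+K^{-2}\ell^{5/12}\big).
\end{equation}
By \eqref{M1} this also holds for $\ell=1$.

For $\ell=p_1^2p_2^2$ we can improve the factor $\ell^{1/4}$ that came from convexity. On the part $q_\pi<\ell$ we have $q_\pi\ll K^3$, so Proposition \ref{level} replaces this factor by $K^{3/4-1/2}$. On the part $q_\pi=\ell$ we use $L(\frac12,\pi)\lle\ell^{1/12}L(\frac12,\pi)^{1/2}$, from (F4). Proposition \ref{level} then replaces the factor by $K^{1/3}$ on average. Since $\ell^{1/6}\asymp K^{2/3}$, we obtain
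\begin{equation}\label{Mav}
\sum_{p_1\neq p_2}|\cM(p_1^2p_2^2)|\lle WK.
\end{equation}

\subsection{Conclusion}

Since $\lambda_f(p)^2-\lambda_f(p^2)=1$, there are $j\in\{1,2\}$ and signs $x_p$ with $\sum_{p\in\mathbb P}x_p\lambda_f(p^j)\gg|\mathbb P|$. Put
$$
\cM^*(\ell)=\int_{\cA(1)}H(\pi)\lambda_\pi(\ell)|L(\hf+it,\pi\otimes g)|^2\dd\pi.
$$
By positivity and the Hecke relations,
\begin{equation}\label{amp}
K^2|L(\hf+it,f\otimes g)|^2\lle\sum_{p_1\neq p_2}|\cM^*(p_1^jp_2^j)|+\sum_p\sum_{0\leq i\leq j}|\cM^*(p^{2i})|.
\end{equation}
The Hecke relations also give
$$
\lambda_\pi(\ell)L_\pi(1;X_0)=\sum_{e\mid d\mid\ell}\frac{\mu(e)\lambda_g(d/e)}{(de)^{1/2+it}}L_\pi\Big(\frac{\ell e}d;\frac{X_0}{de}\Big).
$$
By \eqref{Ml}, the term $(d,e)$ contributes $\lle W(\ell^{-1/2}+K^{-2}\ell^{5/12}d^{-11/12})$ to $\cM^*(\ell)$. This is $\lle W$ for $\ell=p^{2i}$. It is $\lle W/K$ for $\ell=p_1p_2$, and also for $\ell=p_1^2p_2^2$ if $d>1$. The remaining terms are covered by \eqref{Mav}. So the right side of \eqref{amp} is $\lle WK$, and
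$$
|L(\hf+it,f\otimes g)|^2\lle W/K\lle T^{11/12}P^{5/6}.
$$
This proves Theorem \ref{thm2}.

\section{Estimation of moments}\label{moments}

\begin{proof}[Proof of Proposition \ref{fifth}]
Put $j_Y=a(Y^2)w_0$ and $\Theta_Y(v)=F_{1,(1\otimes j_Y)v}$. For a quadruple $\mathbf v=(v_1,\dots,v_4)$ in $C_c^\infty(\R^\times)$ put
$$
M_n(Y;\mathbf v)=\langle\TT_n\Theta_Y(v_1\otimes v_2),\Theta_Y(v_3\otimes v_4)\rangle.
$$
In this proof, implied constants may depend on a compact subset of $\R^\times$ containing the supports of the $v_i$, and they depend polynomially on finitely many Sobolev norms of the $v_i$. Call $\alpha\geq0$ \emph{good} if, for all $\mathbf v$,
$$
\sum_{n\sim N}|M_n(Y;\mathbf v)|\ll N^\alpha\qquad\text{whenever }N\ll Y.
$$
By \eqref{sup}, $\alpha=2$ is good. We show that every $\alpha>0$ is good.

\smallskip\noindent\emph{Step 1: spectral multipliers.}
Let $\mathbf r=\mathbf e_1\mathbf e_2=-4\pi^2y_1y_2$. Conjugating \eqref{casimir} by $1\otimes j_Y$ gives
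$$
\Omega\,\Theta_Y(v)=\Theta_Y\big((Y^2\mathbf r+2\Lambda_g+\hf\mathbf h_1\mathbf h_2+Y^{-2}\mathbf f_1\mathbf f_2)v\big).
$$
Let $v=v_1\otimes v_2$, with $v_1\in C_c^\infty(\R^\times)$ and $v_2$ any smooth vector. Then $(e^{is\mathbf r}v)(y_1,\cdot)=v_1(y_1)\,n(-2\pi sy_1)v_2$, so $\cS(e^{is\mathbf r}v)\ll(1+|s|)^{O(1)}$. By \eqref{sup}, the $s$-derivative of $e^{i(s_0-s)\Omega/Y^2}\Theta_Y(e^{is\mathbf r}v)$ has norm $\ll Y^{-2}(1+|s|)^{O(1)}$. We integrate from $0$ to $s_0$ and apply Fourier inversion in $s_0$. For $m$ in a bounded subset of $C_c^\infty(\R^\times)$, this yields
\begin{equation}\label{mult}
\|m(\Omega/Y^2)\Theta_Y(v)-\Theta_Y(m(\mathbf r)v)\|\ll Y^{-2}.
\end{equation}
The function $m(\mathbf r)v$ has compact support in $(\R^\times)^2$. A Fourier expansion writes it as a sum of pure tensors that do not depend on $m$, with coefficients that decay rapidly, uniformly in $m$. Hence if $\alpha$ is good and the $m_n$ lie in a bounded set, then
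\begin{equation}\label{good}
\sum_{n\sim N}|\langle\TT_nm_n(\Omega/Y^2)\Theta_Y(v_1\otimes v_2),\Theta_Y(v_3\otimes v_4)\rangle|\ll N^\alpha\qquad(N\ll Y).
\end{equation}

\smallskip\noindent\emph{Step 2: monotonicity in $Y$.}
Regrouping the four factors, as in \cite{BR,MV}, we have
\begin{equation}\label{cross}
\langle A_n\Theta_Y(v_1\otimes v_2),\Theta_Y(v_3\otimes v_4)\rangle=\langle j_YF_{n,v_2\otimes v_4^*},F_{n,v_1^*\otimes v_3}\rangle.
\end{equation}
We claim that for smooth $F,F'\in L^2(\Gamma_n\backslash G)$, uniformly in $n$,
\begin{equation}\label{refl}
\langle j_YF,F'\rangle=\sum_iY^{-1+2\theta_i}l_i(F)\overline{l_i(F')}+O\big(Y^{-1+3\eps}\cS(F)\cS(F')\big),
\end{equation}
with finitely many $\theta_i\in(\eps,\frac12]$ and linear forms $l_i$, all independent of $Y$.

To see this, decompose under $\mathrm{PSL}_2(\R)$. The constants give a term with $\theta_i=\frac12$. The tempered part and the complementary series with parameter $\theta\leq\eps$ go into the error, by the standard decay of matrix coefficients \cite[\S2.5]{MV}. A complementary series with $\eps<\theta\leq\frac14$ has a model on functions $b(x)\ll\cS(b)(1+|x|)^{-1-2\theta}$, with inner product $\iint b(x)\overline{b'(x')}|x-x'|^{-1+2\theta}\dd x\dd x'$. In this model
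$$
\langle j_Yb,b'\rangle=Y^{-1+2\theta}\iint b(x)\overline{b'(x')}\,|1+xx'Y^{-2}|^{-1+2\theta}\dd x\dd x'.
$$
Replacing the last factor by $1$ changes the integral by at most a constant times
$$
\cS(b)\cS(b')\int_\R\big||1+zY^{-2}|^{-1+2\theta}-1\big|\frac{1+|\log|z||}{(1+|z|)^{1+2\theta}}\dd z\ll\cS(b)\cS(b')Y^{-4\theta}\log Y.
$$
This proves \eqref{refl}, with $l_i(b)=\int b$.

Put $\mathbf v'=(v_2^*,v_2,v_4^*,v_4)$ and $\mathbf v''=(v_1,v_1^*,v_3,v_3^*)$. The main term of \eqref{refl} is a positive semidefinite form which does not increase with $Y$. So \eqref{hecke}, \eqref{cross} and \eqref{refl} give
\begin{equation}\label{mono}
|M_n(Y;\mathbf v)|\leq\re M_n(Z;\mathbf v')+\re M_n(Z;\mathbf v'')+O(n^\eps Z^{-1+\eps})\qquad(2\leq Z\leq Y).
\end{equation}

\smallskip\noindent\emph{Step 3: the functional equation.}
If a cuspidal $\pi$ occurs in some $F_{1,v}$, then $L(\frac12,\mathrm{Ad}\,g\otimes\pi)L(\frac12,\pi)\neq0$ by the triple product formula \cite{Ic}. So $\pi$ has root number $1$, as do the Eisenstein series. Put $C=|\Lambda_\pi|/4\pi^2$ and suppose that $C$ is large. For $|\re s|\leq\eps$ and $|s|\leq C^\eps$, Stirling's formula gives
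$$
L(\hf+s,\pi)=C^{-s}\big(1+O(C^{-1/2+\eps})\big)L(\hf-s,\pi).
$$
By Mellin inversion and the convexity bound, it follows that
\begin{align}
\sum_n\frac{\lambda_\pi(n)}{\sqrt n}V_1\Big(\frac nN\Big)&=\sum_n\frac{\lambda_\pi(n)}{\sqrt n}V_1\Big(\frac C{nN}\Big)+O(1)\qquad(1\leq N\leq C),\label{fe1}\\
L(\hf,\pi)&=2\sum_n\frac{\lambda_\pi(n)}{\sqrt n}V\Big(\frac n{\sqrt C}\Big)+O(1).\label{fe2}
\end{align}
In the Eisenstein case the poles lie at height $\asymp\sqrt C$ and are absorbed in the errors.

\smallskip\noindent\emph{Step 4: the recursion.}
Let $\alpha$ be good, and fix $0<\delta<1/4$. For large $N\ll Y$ put $Z=N^{1-\delta}\leq Y$. Choose $V_1\geq0$ equal to $1$ on $[1,2]$. By \eqref{mono},
$$
\sum_{n\sim N}|M_n(Y;\mathbf v)|\leq\re\sum_nV_1(n/N)\big(M_n(Z;\mathbf v')+M_n(Z;\mathbf v'')\big)+O(N^{\delta+\eps}).
$$
Choose $m_0\in C_c^\infty(\R^\times)$ such that $m_0(\mathbf r)=1$ on the supports of the tensors involved. By \eqref{mult}, we may insert $m_0(\Omega/Z^2)$ on the right at the cost of $O(N^{1+\eps}Z^{-2})=O(1)$. We then expand spectrally and apply \eqref{fe1}. Up to $O(1)$, the result is bounded by sums of the form \eqref{good}, with $Z$ in place of $Y$ and
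$$
m_n(x)=m_0(x)V_1\Big(\frac{Z^2|x|}{4\pi^2nN}\Big).
$$
These functions vanish unless $n\asymp Z^2/N=N^{1-2\delta}\leq Z$. So the sums are $\ll N^{(1-2\delta)\alpha}$, and $\max(\delta+\eps,(1-2\delta)\alpha)$ is good. Iterating, we see that $\delta+\eps$ is good. Hence every positive exponent is good.

\smallskip\noindent\emph{Step 5: conclusion.}
Let $m_0\in C_c^\infty(0,\infty)$ be nonnegative and equal to $1$ on $[c_1,c_2]$. By (F1),
$$
\|F\|_*^2=\int m_0(\Lambda_\pi/Y^2)\|w_\pi\|^2L(\hf,\pi)\dd\pi
$$
defines a seminorm, and $\|F\|_*\ll Y^{1/2}\|F\|$ by convexity. The integral in the proposition is at most $\|m_0(\Omega/Y^2)\Theta_Y(v_1\otimes w_0v_2)\|_*^2$. By Step 1 it suffices to bound $\|\Theta_Y(v_3\otimes v_4)\|_*^2$ for $v_3,v_4\in C_c^\infty(\R^\times)$. We insert \eqref{fe2} and apply \eqref{good} with $m_n(x)=m_0(x)V(2\pi n/(Y\sqrt x))$. This gives $O(Y^\eps)$.
\end{proof}

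The next two proofs use a consequence of the approximate functional equation \cite[Theorem 5.3]{IK}. For $\pi\in\cA(\ell)$ with $|r_\pi|\leq t$,
\begin{equation}\label{afe}
|L(\hf+2it,\pi)|^2\ll T^\eps\sum_{\substack{N\leq\sqrt\ell\,tT^\eps\\\text{dyadic}}}\int_{|t'-2t|\leq T^\eps}\Big|\sum_n\frac{\lambda_\pi(n)}{n^{1/2+it'}}V_1\Big(\frac nN\Big)\Big|^2\dd t'+T^{-A}.
\end{equation}
Below, $U,U_1,U_2,\dots$ are flat functions on the indicated dyadic ranges, and they may change from line to line.

\begin{proof}[Proof of Proposition \ref{cubic}]
Insert \eqref{afe}. By (F1), we may majorize the range of $\pi$ by $O(T^\eps)$ weights from Lemma \ref{kuz}, with $\nu\asymp Y$ and with $Y^2T^{-\eps}$ in place of $W$. Where these weights are not negligible, $L(\frac12,\pi)=\sum_r\lambda_\pi(r)r^{-1/2}V(r/(Y^2T^\eps))$ up to a negligible error. We open the square and use $\lambda_\pi(m)\lambda_\pi(n)=\sum_{d\mid(m,n)}\lambda_\pi(mn/d^2)$. Each $d$ has weight $1/d$ and replaces $N$ by $N/d$, so it suffices to treat $d=1$.

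Apply Lemma \ref{kuz} to $\lambda_\pi(r)\lambda_\pi(mn)$. The diagonal is $\lle Y^2$. The function $e^{i(\omega_\nu(x)-x)}$ is flat on the support of $\phi_\pm$. So the other terms reduce to sums
$$
\Sigma=\frac{Y^2}{NC\sqrt{Rx_1}}\sum_{r\asymp R}\ \sum_{m,n\asymp N}\ \sum_{c\asymp C}S(r,mn;c)\,e\Big(\pm\frac{2\sqrt{rmn}}c\Big)\Big(\frac mn\Big)^{it'}U(r,m,n,c),
$$
with $N\ll tT^\eps$ and $x_1=N\sqrt R/C\gg Y^2T^{-\eps}$.

Poisson summation in $r$ gives a sum over $(q,c)=1$ of
$$
e\Big(\mp\frac{mn\bar q}c\Big)\int U\,e\Big(\pm\frac{2\sqrt{rmn}-qr}c\Big)\dd r.
$$
The stationary point is $r=mn/q^2$, which forces $q\asymp Q=N/\sqrt R$. The integral is then $Rx_1^{-1/2}e(\pm mn/cq)$ times a flat function. We use $1/cq-\bar q/c\equiv\bar c/q\pmod1$ and separate variables. It remains to bound
$$
\frac{Y^2}{N^2}\sum_{(c,q)=1}\sum_{m,n}e\Big(\pm\frac{mn\bar c}q\Big)\Big(\frac mn\Big)^{it'}U_1(m)U_2(n)U_3(c)U_4(q).
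$$
Next apply Poisson summation in $n$. The dual variable satisfies $cj\equiv\pm m\pmod q$ and $j\asymp Qt/N$, and the integral is $Nt^{-1/2}(j/q)^{it'}$ times a flat function. Writing $cj-qk=\pm m$, we are left with
$$
\frac{Y^2}{N\sqrt t}\sum_{(c,q)=1}\sum_j\sum_{k\in\Z}\Big(\frac jq\Big)^{it'}U_2(j)U_3(c)U_4(q)\,\mathfrak k(cj-qk),\qquad\mathfrak k(\pm m)=m^{it'}U_1(m).
$$
Here $cj\asymp N_1:=Nt/x_1$ and $qk\ll N_1+N$. We remove the condition $(c,q)=1$ by a M\"obius sum over $e\mid(c,q)$.

By van der Corput's test, $\sum_m\mathfrak k(m)e(m\theta)\lle\sqrt t$ uniformly in $\theta$. So convolution with $\mathfrak k$ has norm $\lle\sqrt t$ on square-summable sequences. Group the variables as $cj$ and $qk$. By the divisor bound, the terms with $k\neq0$ contribute
$$
\lle\frac{Y^2}N\sum_{e\ll C}\frac{\sqrt{N_1(N_1+N)}}e\lle Y^2\bigg(\frac t{x_1}+\sqrt{\frac t{x_1}}\bigg)\lle t+Y\sqrt t.
$$
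For $k=0$, the sum over $q$ is $\lle\sqrt t$ by the same test, and there are $\lle N/e$ pairs $(c,j)$. These terms contribute $\lle Y^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{second}]
Insert \eqref{afe} and apply Lemma \ref{kuz} with $\nu=0$ and with $W_1=(T/\ell)^{2/3}$ in place of $W$. The diagonal is $\lle\ell W_1$. The other terms reduce to
$$
\frac{\ell W_1}{NC\sqrt{x_1}}\sum_{\substack{c\asymp C\\\ell\mid c}}\ \sum_{m,n\asymp N}S(m,n;c)\,e\Big(\pm\frac{2\sqrt{mn}}c\Big)\Big(\frac mn\Big)^{it'}U(m,n,c),
$$
where $x_1=N/C$ satisfies $W_1T^{-\eps}\ll x_1\ll T^{1+\eps}\ell^{-1/2}\ll T^{29/30}$. By Poisson summation, the sum over $m,n$ equals
$$
\sum_{ab\equiv1\ (\mathrm{mod}\ c)}\iint U(y_1,y_2,c)\Big(\frac{y_1}{y_2}\Big)^{it'}e\Big(\frac{\pm2\sqrt{y_1y_2}-ay_1-by_2}c\Big)\dd y_1\dd y_2.
$$
The integral is negligible unless $|a|,|b|\asymp T/x_1$. The Hessian of the phase is $t'\,\mathrm{diag}(-y_1^{-2},y_2^{-2})+O(x_1/N^2)$, so two-dimensional stationary phase bounds the integral by $\lle N^2/T$. Since $ab-1$ is a nonzero multiple of $\ell$, the divisor bound shows that there are $\lle T^2/(x_1^2\ell)$ triples $(a,b,c)$. The total is $\lle W_1Tx_1^{-3/2}\lle TW_1^{-1/2}$. Finally, $TW_1^{-1/2}=\ell W_1=\ell^{1/3}T^{2/3}$.
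\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
By the triangle inequality we may take $v=v_1\otimes v_2$, with Sobolev norms $\ll T^\eps$. The Fricke involution of level $\ell$ takes $F_{\ell,v_1\otimes v_2}$ to $F_{\ell,v_2\otimes v_1}$. For $p\mid\ell$, the projection of $F_{\ell,v}$ to the functions of level $\ell/p$ is
$$
\big(p^{-1/2}\lambda_g(p)\varphi_{v_1}(a(\ell/p)\,\cdot)-p^{-1}\varphi_{v_1}(a(\ell/p^2)\,\cdot)\big)\varphi_{v_2},
$$
which has norm $\lle K^{-1/2}$. Each translate in \eqref{spectral} with $q_\pi<\ell$ has level $\ell/p$ for some $p\mid\ell$, or is the Fricke image of such a function. Since the translates are almost orthogonal, the first assertion follows. Likewise $\langle F_{\ell,v},1\rangle\lle\ell^{-1/2}$.

Now let $q_\pi=\ell$. Then $\lambda_\pi(n)=0$ unless $(n,\ell)=1$. Also $L(s,\pi)=\epsilon_\pi\ell^{1/2-s}\gamma(s,\pi_\infty)L(1-s,\pi)$, where $\epsilon_\pi$ is the Fricke eigenvalue. Hence
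$$
L(\hf,\pi)=\sum_n\frac{\lambda_\pi(n)}{\sqrt n}\,\frac1{2\pi i}\int_{(\eta)}\widetilde V(z)\Big(\frac{\sqrt\ell}n\Big)^z\big(1+\epsilon_\pi\gamma(\hf-z,\pi_\infty)\big)\dd z.
$$
The part of $F_{\ell,v}$ with $|\Lambda_\pi|>T^\eta$ is negligible, so we may truncate at $n\leq N=K^2T^\eta$.

To handle $\gamma$, we use the local functional equation of Godement and Jacquet \cite{GJ}:
$$
\gamma(\hf-z,\pi_\infty)\int\Phi(x)|\det x|^{-1-z}\pi_\infty(x)\dd x=\int\widehat\Phi(x)|\det x|^{-1+z}\pi_\infty(x^{-1})\dd x.
$$
Here $\mathrm dx$ is Lebesgue measure on $2\times2$ matrices, and $\Phi$ is sufficiently smooth with compact support in $\mathrm{GL}_2(\R)$. The right side converges absolutely for $\re z=\eta$. An elliptic parametrix gives $v=\sum_{i=1,2}\int_G\phi_i(x)\,xD_iv\dd x$, with fixed differential operators $D_i$ and fixed compactly supported $\phi_i$ of high finite smoothness. Choose $\Phi$ so that the integral on the left above is $\pi_\infty(\phi_i)$. We obtain
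$$
\gamma(\hf-z,\pi_\infty)w_\pi(v)=\sum_i\int_G\phi_{i,z}(x)w_\pi(xD_iv)\dd x,\qquad\int_G|\phi_{i,z}(x)|\,\|x\|^\eta\dd x\ll(1+|z|)^{O(1)}.
$$
Here $\|x\|$ is the norm of a representative of determinant $\pm1$, and $\phi_{i,z}$ does not depend on $\pi$ or $\ell$. It therefore suffices to prove that
\begin{equation}\label{goal}
\sum_{p_1\neq p_2}\ \sum_{\substack{n\leq N\\(n,\ell)=1}}\big|\langle\TT_nF^{\mathrm{new}}_{\ell,xv_1\otimes xv_2},F_{\ell,v_3\otimes v_4}\rangle\big|\lle K^2\|x\|^\eta
\end{equation}
for $x\in G$ and vectors $v_i$, independent of $\ell$, with Sobolev norms $\ll T^\eps$. The superscript denotes the part with $q_\pi=\ell$. By (F2) and the first paragraph, dropping it costs $\lle N^{1/2}/K+N/\ell\lle1$ for each $\ell$.

Regrouping the four factors gives
$$
\langle A_nF_{\ell,xv_1\otimes xv_2},F_{\ell,v_3\otimes v_4}\rangle=\langle A_\ell F_{n,xv_1\otimes v_3^*},F_{n,(xv_2)^*\otimes v_4}\rangle.
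$$
The two functions on the right do not depend on $\ell$. By \eqref{sup}, their $L^2$-norms are $\ll T^\eps$ and their Sobolev norms are $\ll T^\eps\|x\|^{O(1)}$. On $\pi'\in\cA(n)$, the operator $A_\ell$ acts by
$$
\prod_{p\mid\ell}\frac{p\lambda_{\pi'}(p^2)-1}{p^2+p}.
$$
By (F2), the absolute values of these numbers sum over $p_1\neq p_2$ to $O((T+|\Lambda_{\pi'}|)^\eps)$. Interpolating between the two norms, we see that the nonconstant spectrum contributes $\ll(T\|x\|)^\eps$ for each $n$.

The constants contribute $\ll T^\eps K^2\alpha(n)^2$, where $\alpha(n)\ll n^{-1/2}\sum_{e^2\mid n}|\lambda_g(n/e^2)|/e$ is the eigenvalue of $A_n$ on $g$. By (F2), $\sum_{n\leq N}\alpha(n)^2\ll N^\eps$. Summing over $n\leq N$ by means of \eqref{hecke} proves \eqref{goal}.
\end{proof}

\section{Estimation of integrals}\label{integrals}

\begin{proof}[Proof of Lemma \ref{kuz}]
Write $H(r)$ for the weight as a function of $r_\pi$. Add the Kuznetsov formula with test function $H$ to the Petersson formulas with weights $\pi^{-2}(k-1)H(i(k-1)/2)$; see \cite[Chapters 14 and 16]{IK}. At level one, every cusp form then has weight $2H(\pi)/L(1,\mathrm{Ad}\,\pi)$. Up to an absolute constant, this gives the stated identity, with $H_0\ll W$ and
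$$
\phi(x)=\frac{2i}\pi\int_\R J_{2ir}(x)\frac{rH(r)}{\cosh\pi r}\dd r+\frac2\pi\sum_{k\geq2\text{ even}}i^k(k-1)H\Big(\frac{i(k-1)}2\Big)J_{k-1}(x).
$$
At level $\ell$, the inequality follows by keeping only the newvectors, since $H\geq0$ on the whole spectrum.

For $a\in\Z$ put
$$
\mathcal I_a(\Phi)=\frac1{2\pi i}\int_{(1/2)}\frac{\Phi(s)\dd s}{\cos(\pi(s-a)/2)}+\sum_{n\geq1}\operatorname*{Res}_{s=n}\frac{\Phi(s)}{\cos(\pi(s-a)/2)}.
$$
The value does not change if we move the line and sum the residues to its right. Hence $\mathcal I_a(\Phi(\cdot\pm1))=\pm\mathcal I_{a+1}(\Phi)$. We have $\phi(x)=\mathcal I_0(sb(s)J_s(x))$, where $b(s)=b_0(s^2)$ and $b_0(z)=\exp(-(z/4+\nu^2)^2/W^2)$. The recurrence $2sJ_s=x(J_{s-1}+J_{s+1})$ gives
$$
\mathcal I_a(sbJ_s)=x\,\mathcal I_{a+1}(s(\delta b)J_s),\qquad\delta b(s)=\frac{b(s-1)-b(s+1)}{2s}.
$$
By induction, $\delta^jb(s)$ is $(-2)^jj!$ times the divided difference of $b_0$ at the points $(s-j)^2,(s-j+2)^2,\dots,(s+j)^2$. It is therefore controlled by $b_0^{(j)}$ on their convex hull. As $W\geq1+\nu$, we get $\delta^jb(s)\ll W^{-j}(1+|s|/W)^{-A}$ for real $s$ and for $\re s=\frac12$. Also $|J_n(x)|\leq1$, and $J_s(x)\ll x^{1/2}e^{\pi|s|/2}$ for $\re s=\frac12$. Thus $\phi(x)\ll W^2(1+x)(x/W)^j$ for every $j$. This proves \eqref{phi} for $x\leq2WT^{-\eps}$.

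For $x\geq WT^{-\eps}$ we may restrict to $|r^2-\nu^2|\leq WT^\eps$, where $|r|=o(x)$. By Debye's expansions, both $(J_{2ir}(x)-J_{-2ir}(x))/\sinh\pi r$ and, for $r=i(k-1)/2$, the function $J_{k-1}(x)$ have the form $x^{-1/2}\sum_\pm e^{\pm i\omega_r(x)}b_\pm(x)$, with $x^jb_\pm^{(j)}\ll1$. Finally $x^j\partial^j(\omega_r-\omega_\nu)\ll|r^2-\nu^2|/x\ll T^\eps$, and \eqref{phi} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemI}]
By \eqref{Wcond}, we have $t/x\ll T^{-\eta/2}$ and $\mu_f^2/x\ll tT^{-\eta/2}$ on the support. Integration by parts disposes of $I^-$, and of the part of $I^+$ containing $e^{i\epsilon x\sqrt y}$. The remaining phase is
$$
\varrho(x)=\epsilon(\omega_\nu(x)-x\sqrt y)-2t\log x,\qquad
x\varrho'(x)=\epsilon\Big(\sqrt{x^2+4\mu_f^2}-x\sqrt y\Big)-2t.
$$
So the integral is negligible unless $\epsilon(1-y)\asymp t/x_1$. In that case the amplitude is $x_1^{-1}$ times a flat function. Moreover $x^2\varrho''\asymp t$, and $x^i\xi^j\partial_x^i\partial_\xi^j\varrho\ll t$ for $i+j\geq1$. Stationary phase gives $t^{-1/2}e^{i\varrho(x_0)}U(\xi)$, where
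$$
x_0=2\epsilon t\xi\sqrt y\,\Big(1+\sqrt{1+\beta/(\xi-1)}\Big).
$$
Since $\mathrm dy/\mathrm d\xi=\xi^{-2}$, we find that
$$
\frac{\mathrm d}{\mathrm d\xi}\varrho(x_0)=-\frac{\epsilon x_0}{2\xi^2\sqrt y}=-\frac{2t}\xi+\psi'(\xi).
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemK}]
By \eqref{casimir} and \eqref{kappa},
\begin{equation}\label{ode}
\kappa_\pi(\mathcal Du)=\Lambda_\pi\kappa_\pi(u),\qquad\mathcal D=\xi(1-\xi)\partial_\xi^2+\frac{\Lambda_g}{\xi(1-\xi)}.
\end{equation}

(1) We have $\mathcal D(e^{i\psi}U)=e^{i\psi}(\Lambda(\xi)U+YU_1)$, with $U_1$ flat and $\Lambda(\xi)=\xi(\xi-1)\psi'(\xi)^2\asymp Y^2$. Choose $c_1,c_2$ so that $2c_1Y^2\leq\Lambda(\xi)\leq c_2Y^2/2$ on the support. Applying \eqref{ode} to $u/(\Lambda(\xi)-\Lambda_\pi)$ gives
$$
\kappa_\pi(e^{i\psi}U)=\frac Y{Y^2+|\Lambda_\pi|}\kappa_\pi(e^{i\psi}U_2)
$$
with $U_2$ flat. We iterate this and finish with the bound $\kappa_\pi(e^{i\psi}U)\ll(T+|\Lambda_\pi|)^{O(1)}$. That bound follows from \eqref{soft}, by Bessel's inequality for cusp forms and by Rankin--Selberg unfolding for Eisenstein series.

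(2) As $F_{1,v}$ is symmetric in its two factors, $\kappa_\pi$ is invariant under $\xi\mapsto1-\xi$. So we may work on $\xi>1$, where we put $\xi=\cosh^2(\rho/2)$. Then \eqref{ode} says that
$$
\kappa_\pi(u)=\int_0^\infty u\,\frac{k(\rho)}{\sqrt{\sinh\rho}}\dd\rho,\qquad k''+\Big(r_\pi^2+\frac{4\Lambda_g-3/4}{\sinh^2\rho}\Big)k=0,
$$
for a smooth function $k$. Here $r_\pi\asymp Y$. Put $k_\pm=\frac12e^{\mp ir_\pi\rho}(k\pm k'/(ir_\pi))$, so that $k=\sum_\pm k_\pm e^{\pm ir_\pi\rho}$. The differential equation gives
$$
k_\pm'\ll\frac{|k_+|+|k_-|}{Y\sinh^2\rho}.
$$
By Gronwall's inequality, there is a number $\mathfrak a\geq0$ such that, on $[1/Y,\infty)$, we have $|k_+|+|k_-|\asymp\mathfrak a$ and the $k_\pm$ have total variation $O(\mathfrak a)$. On the support of $u$ we have $\sinh\rho\asymp\Xi$ and $|\mathrm d^2\psi/\mathrm d\rho^2|\asymp Y$. The second derivative test now gives
\begin{equation}\label{upper}
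\kappa_\pi(u)\lle\mathfrak a\,(\Xi Y)^{-1/2}.
\end{equation}

Choose $v_1=1$ on $[1,3]$. Let $v_2\geq0$ be nonzero and supported in $[-1-\delta,-1]$, for a small fixed $\delta$. Write $w=w_\pi(v_1\otimes a(Y^2)v_2)$. For $1\leq y\leq2$, \eqref{kappa} gives
$$
w(y)=\int v_2\big(-yY^2\sinh^2(\rho/2)\big)\frac{k(\rho)}{\sqrt{\sinh\rho}}\dd\rho=m(y)\big(k(\rho_y)+O(\delta\mathfrak a)\big).
$$
Here $\sinh(\rho_y/2)=1/(Y\sqrt y)$, and $m(y)\gg_\delta Y^{-1/2}$ is the same integral with $k$ replaced by $1$. The points $\rho_y$ fill an interval of length $\asymp1/Y$. On it $|k|+|k'|/Y\asymp\mathfrak a$ and $k''\ll Y^2\mathfrak a$, so $\int_1^2|k(\rho_y)|^2\dd y\gg\mathfrak a^2$. If $\delta$ is small enough, it follows that $\|w\|\gg\mathfrak aY^{-1/2}$. Together with \eqref{upper} this proves (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemP}]
We first compute the part of \eqref{shifted} that comes from $\pi=|\cdot|^z\boxplus|\cdot|^{-z}$, $z\in i\R$. The corresponding component of $F_{\ell,v}$ is the Eisenstein series built from the Mellin transforms of the constant terms of $F_{\ell,v}$, averaged over the cusps with a given denominator (see \cite{Yo}).

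Let $\gamma\in\mathrm{SL}_2(\Z)$ have lower left entry $c$. Put $\ell_1=(c,\ell)$, $\ell_2=\ell/\ell_1$ and $\ell_0=(\ell_1,\ell_2)$. Then $a(\ell)\gamma\in\mathrm{SL}_2(\Z)\mat{\ell_1}b0{\ell_2}$, and the cusps with denominator $\ell_1$ correspond to the reduced classes $b$ modulo $\ell_0$. Multiply the two Fourier expansions, take the constant term of $F_{\ell,v}(\gamma\,\cdot)$ at $a(y)x$, average over $b$, and integrate against $y^{z-1/2}\mathrm d^\times y$. The result is $\cR(\ell_1,z)\Psi_z(x)$, where
\begin{align*}
\Psi_z(x)&=\int_{\R^\times}(xv)(y,-y)|y|^{z-1/2}\,\mathrm d^\times y,\\
\cR(\ell_1,z)&=\frac{\ell_0}{\varphi(\ell_0)\sqrt\ell}\sum_{j\geq1}\frac{\lambda_g(j\ell_1/\ell_0)\lambda_g(j\ell_2/\ell_0)S(j,0;\ell_0)}j\Big(\frac{j\ell_1}{\ell_0}\Big)^{1/2-z}.
\end{align*}
Apart from the Euler factors at $p\mid\ell$, the series is $L(\frac12+z,g\otimes g)/\zeta(1+2z)$. So $\cR$ continues holomorphically to $0\leq\re z<\frac12$. Since $|S(j,0;\ell_0)|\leq(j,\ell_0)$ and $|\lambda_g(p)|\leq\log T$ for $p\mid\ell$,
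\begin{equation}\label{Rbound}
\cR(\ell_1,z)\lle\ell^{-1/2}(1+|z|)\qquad(\re z=\hf-\eps).
\end{equation}

Put $\mathcal J_z(v)=\int_\R\Psi_z(w_0n(b))e(-b)\dd b$, and let $\zeta^{(\ell)}$ be $\zeta$ without its factors at $p\mid\ell$. The $h$-th Fourier coefficient of the Eisenstein series at $a(1/h)$ is
$$
\frac{\mathcal J_z(v)}{h^{1/2+z}}\sum_{c\geq1}\frac{S(h,0;c)}{c^{1-2z}}\cR((c,\ell),z)
=\frac{\mathcal J_z(v)}{\zeta^{(\ell)}(1-2z)\sqrt h}\sum_{dd'=h}\Big(\frac d{d'}\Big)^z\cR^*(d,z),
$$
where $\cR^*(d,z)=\sum_{e\mid\ell}\mu(e)e^{2z-1}\cR((de,\ell),z)$. The spectral component is invariant under $z\mapsto-z$, so the poles $s=\frac12\pm z$ of \eqref{mellin} contribute equally. In the residue at $s=\frac12-z$, the factor $\zeta^{(\ell)}(1-2z)$ cancels. Up to a bounded factor and a negligible error, $\mathcal P_\ell(u)$ is therefore
\begin{equation}\label{polar}
\int_{-it/2}^{it/2}\widetilde V(\hf-z)\Big(\frac{\ell X}\Xi\Big)^{1/2-z}\mathcal J_z\big(a(1/\Xi)v_z\big)\,\zeta^{(\ell)}(1-2it)\,\zeta^{(\ell)}(1-2z-2it)\,\cR^\sharp(z)\dd z,
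\end{equation}
where $v_z=|y_1|^{z-1/2}v_u$ and
$$
\cR^\sharp(z)=\prod_{p\mid\ell}(1-p^{2z+2it-2})^{-1}\sum_{d,d'\mid\ell^\infty}\frac{\sigma_{2it}(dd')\cR^*(d,z)}{d^{1-2z}d'}.
$$

For the vector $v_z$ and $0\leq\re z<\frac12$, the Iwasawa decomposition gives
$$
\partial_b^j\Psi_z(w_0n(b))\lle(1+|z|)^{O(1)}(1+|b|)^{2\re z-1-j}\qquad(0\leq j\leq2).
$$
Also $\mathcal J_z(a(y)v_z)=y^{1/2+z}\int\Psi_z(w_0n(b))e(-yb)\dd b$. We integrate by parts in the range $|b|>1/y$. This shows that $\mathcal J_z(a(1/\Xi)v_z)$ is holomorphic in the strip, and that it is $\lle(1+|z|)^{O(1)}$ on $\re z=\frac12-\eps$.

Now move the contour in \eqref{polar} to $\re z=\frac12-\eps$. No pole is crossed, and the horizontal segments are negligible by the decay of $\widetilde V$. On the new line we have $\zeta^{(\ell)}(1-2z-2it)\lle\sqrt t$, and $\cR^\sharp(z)\lle\ell^{-1/2}(1+|z|)$ by \eqref{Rbound}. Hence $\mathcal P_\ell(u)\lle\sqrt{t/\ell}$.
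\end{proof}

\end{document}
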